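# Densities of elliptic curves over number fields ordered by truncated discriminant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a number field and let $3\le r\le\infty$. Order the elliptic curves over $F$ by the norm of the minimal discriminant, with every prime exponent larger than $r$ replaced by $r$. For finite $r$ this invariant is at most the $r$th power of the norm of the conductor. We prove unconditionally that the number of curves up to $X$ is asymptotic to an explicit multiple of $X^{5/6}$, and that local conditions at finitely or infinitely many primes have the expected Euler product density. No restriction is placed on the height or the Szpiro ratio. We also show that the average rank is bounded in these orderings, and that Watkins's asymptotic for the conductor holds among curves whose reducible fibres lie over primes of small product.

The proofs distribute the curves of large height among pencils of binary quartic forms, and apply the determinant method along the Riccati equation satisfied by their roots.

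## 1. Introduction

In this paper we count the elliptic curves over a number field $F$ in orderings which do not directly limit the size of their coefficients. Cremona and Sadek [CS] showed that, for Weierstrass equations over $\mathbb Q$ ordered by height, global densities are products of local ones, and they raised the question of other number fields. We prove such a product formula over every number field, in orderings which depend only on the bad reduction of the curve.

Let $q_v$ be the norm of a finite place $v$. For an elliptic curve $E/F$, let $\mathfrak D$ be its minimal discriminant ideal and $f_v$ its conductor exponent. Put
$$\Delta_r(E)=\prod_v q_v^{\min(v(\mathfrak D),r)},\qquad N(E)=\prod_v q_v^{f_v},\qquad \operatorname{ht}(E)=\Delta_\infty(E)\prod_{v\mid\infty}\max(1,|j(E)|_v).$$
Then $\operatorname{ht}$ is comparable with the naive height, and $N\ll\Delta_3\le N^3$. Curves are counted up to $F$-isomorphism.

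Haar measure on minimal Weierstrass equations induces a probability measure $m_v$ on elliptic curves over $F_v$. A *large family* $\mathcal U$ is given by a locally constant condition $U_v$ at each finite place, where for almost all $v$ the condition holds whenever $v(\mathfrak D)\le1$.

**Theorem 1.1.** *Let $3\le r\le\infty$ and let $\mathcal U$ be a large family. Then*
$$\lim_{X\to\infty}\frac{\#\{E\in\mathcal U:\Delta_r(E)\le X\}}{X^{5/6}}=c_F\prod_v\int_{U_v}q_v^{\frac56\max(0,\,v(\mathfrak D)-r)}\,dm_v,$$
*where $c_F>0$ is given by (2.1).*

For example, when $r=\infty$ the proportion of semistable curves is $\zeta_F(10)/\zeta_F(2)$, and the proportion with square-free minimal discriminant is $\zeta_F(10)\prod_v(1-2q_v^{-2}+q_v^{-3})$. The special case $F=\mathbb Q$, $r=\infty$ is the formula predicted by Brumer and McGuinness [BM]. The main point is that $r$ may be finite, so that the curves counted may have arbitrarily large discriminant, supported on a varying set of primes.

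**Theorem 1.2.** *There is $\eta>0$ such that, for $3\le r\le\infty$ and $T\ge1$,*
$$\#\{E:\Delta_r(E)\le X,\ \operatorname{ht}(E)>T\Delta_r(E)\}\ll_F X^{5/6}T^{-1/20}+X^{5/6-\eta}.$$
*The average rank of elliptic curves over $F$ ordered by $\Delta_r$ is bounded.*

Let $R(E)$ be the product of the $q_v$ with $v(\mathfrak D)>f_v$. These are the places where the special fibre is geometrically reducible.

**Theorem 1.3.** *There is $\eta>0$ such that, for every large family $\mathcal U$,*
$$\lim_{X\to\infty}\frac{\#\{E\in\mathcal U:N(E)\le X,\ R(E)\le X^\eta\}}{X^{5/6}}=c_F\prod_v\int_{U_v}q_v^{\frac56(v(\mathfrak D)-f_v)}\,dm_v.$$

We do not remove the condition on $R(E)$, which would give Watkins's conjecture [Wa] in full. Our value of $\eta$ is very small.

Section 2 describes the local factors. In Section 3 we deduce all three theorems from a bound for the number of curves of very large height, Theorem 3.2, which is proved in Sections 4–6. Such a curve gives a binary quartic form with a very good rational approximation to a root. We place this form in a pencil along which the root varies slowly, using fewer than $X^{5/6}$ pencils in all. The roots in a pencil satisfy a Riccati equation. This lets us use derivatives in the determinant method and obtain a bound which is uniform in the height.

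### 1.1. Related work

Over $\mathbb Q$, the number of curves of discriminant or conductor at most $X$ is $\gg X^{5/6}$ and $\ll X^{1+\epsilon}$, by Fouvry, Nair and Tenenbaum [FNT] and Duke and Kowalski [DK]. Shankar, Shankar and Wang [SSW] obtained asymptotics for families in which $j$ is small and either $\Delta/N$ is square-free or the Szpiro ratio is below $7/4$.

The closest work is that of Chan and Koymans [CK]. Improving on Elkies [El] and Young [Yo], they prove the Brumer–McGuinness formula for curves with $c_4\le X^{8/3-\epsilon}$, and hence in full under the $abc$ conjecture. Like us, they start from Mordell's quartic [Mo].

Jeong, Oh and Park [JOP] deduce Watkins's conjecture over $\mathbb Q$ from Vojta's truncated height inequality, of which OpenAI has announced a proof. Granting that inequality, their count is stronger than ours for $F=\mathbb Q$. We use neither it nor any form of $abc$. Over number fields, densities for the ordering by height were found by Bekyel [Be], Phillips [Ph] and Oller [Ol].

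Several of our tools are borrowed. The determinant method is due to Bombieri and Pila [BP] and Heath-Brown [H1], and we use its form for points near a curve [H2]. The gain from the height of an auxiliary curve appears in [EV]. The use of Riccati equations and Wronskians goes back to Thue, our zero estimate is a simple case of Shidlovsky's lemma, and the division of approximations into classes is Mahler's.

## 2. Local densities

### 2.1. Notation

Absolute values are normalised so that the product formula holds, and are extended to $\bar F_v$. We write $\ell_v=\log q_v$, and $h$ for the logarithmic Weil height relative to $F$. Implied constants may depend on $F$.

Fix a finite set $S_0$ containing the archimedean places, the primes dividing $6$, primes representing all ideal classes, and the finitely many primes excluded in Lemma 5.1. The symbol $O_v(1)$ denotes a bounded quantity which is zero for $v\notin S_0$. Likewise the constant in $\ll_v$ is $1$ for $v\notin S_0$. An element of $\bar F_v$ is *small* if its absolute value is less than $1$ for $v\notin S_0$, or less than a suitable constant for $v\in S_0$.

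### 2.2. The local factors

By [CS, §2], minimal equations have measure $1-q^{-10}$, where $q=q_v$. Those of type $\mathrm I_0$ have measure $1-1/q$, and those of type $\mathrm I_n$ have measure $(q-1)^2/q^{n+2}$.

Let $e_v$ denote either $\min(v(\mathfrak D),r)$ or $f_v$. The integral of $q^{\frac56(v(\mathfrak D)-e_v)}$ is finite, since $m_v(v(\mathfrak D)=n)\ll q^{-n}$ with a constant depending on $v$. For $v\nmid6$, the table in [CS] shows that the types $\mathrm I_n$ with $n\ge2$ contribute $O(q^{-7/6})$ and the additive types $O(q^{-5/3})$. Hence our Euler products converge absolutely.

Nonsingular integral equations with the same $(c_4,c_6)$ form one free orbit under translations. The coefficients, as functions of the three translation parameters and of $c_4,c_6$, have Jacobian $\pm12/(48\cdot864)=\pm1/3456$. So the pairs $(c_4,c_6)$ of minimal equations satisfying $U_v$ have measure $|3456|_v(1-q^{-10})m_v(U_v)$.

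For $v\mid\infty$ let $V_v=|3456|_v^{-1}\operatorname{vol}\{(c_4,c_6)\in F_v^2:|\Delta|_v\le1\}$, using twice Lebesgue measure on $\mathbb C$. This is finite, because the part with $|j|_v>J$ has volume $O(J^{-1/6})$. With the usual notation for the invariants of $F$, put
$$c_F=\frac{2\cdot10^{r_1+r_2-1}h_FR_F}{w_F|d_F|\zeta_F(10)}\prod_{v\mid\infty}V_v.\tag{2.1}$$

## 3. Global densities for elliptic curves

Each curve has invariants $(c_4,c_6)\in\mathcal O_F^2$, unique up to the action of units, with $(\Delta)=\mathfrak a^{12}\mathfrak D$ for one of our class representatives $\mathfrak a$. Recall that a product of discs of volume $V$ in $F\otimes\mathbb R$ contains $O(1+V/\mathrm N\mathfrak m)$ elements of any class modulo $\mathfrak m$. If it is centred at $0$, it contains $O(V/\mathrm N\mathfrak m)$ nonzero elements of $\mathfrak m$.

### 3.1. Curves with bounded $j$-invariant

**Proposition 3.1.** *The number of $E\in\mathcal U$ with $\Delta_\infty(E)\le X$ and $|j|_v\le T$ for all $v\mid\infty$ is $\bigl(c_F(T)\prod_vm_v(U_v)+o(1)\bigr)X^{5/6}$, where $c_F(T)\to c_F$ as $T\to\infty$.*

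*Proof.* Fix $\mathfrak a$. Modulo a free part of the unit group, the pairs lie in a weighted dilate of a fixed bounded Jordan measurable region. Let $V_v(T)$ be $V_v$ with the extra condition $|j|_v\le T$. In the coordinates $s_v=|\Delta|_v^{5/6}$, the volume element divided by $\prod_{v\mid\infty}|3456|_v$ is $\prod V_v(T)\,ds_v$, and a unit $u$ multiplies $s_v$ by $|u|_v^{10}$. So the region has normalised volume
$$10^{r_1+r_2-1}R_F\,X^{5/6}\,\mathrm N\mathfrak a^{10}\prod_{v\mid\infty}V_v(T).$$
The lattice $\mathfrak a^4\times\mathfrak a^6$ has covolume $|d_F|\mathrm N\mathfrak a^{10}$, and the roots of unity have generic orbits of size $w_F/2$. With §2.2, this gives the expected count when conditions are imposed only at places with $q_v\le M$.

For large $M$, a pair failing the condition at a larger prime has $v(\Delta)\ge2$, so $q_v\ll X^{1/2}$. The pairs with $c_4=0$ are negligible. Fixing $c_4\neq0$ first, and separating the cases $v(c_4)=0$ and $v(c_4)>0$, we find $O(X^{5/6}q_v^{-2}+X^{1/3})$ others. The sum over $v$ is $O(X^{5/6}/M+X^{5/6}/\log X)$. Let $M\to\infty$. ∎

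### 3.2. Curves of large height

Let $j\ne0,1728$. For $v\notin S_0$ let $k_v$ be the least value of $v(\mathfrak D)$ among curves with invariant $j$; the only other value is $k_v+6$. We have $k_v=-v(j)$ if $v(j)<0$, and $k_v\in\{0,2,3,4\}$ otherwise. Divide the places with $k_v>0$ into three sets:
$$\mathcal M:\ v(j)\in\{-1,-2\},\qquad \mathcal R:\ v(j)\le-3,\qquad\mathcal P:\ v(j)\ge0.$$
A set of places used as a subscript denotes a sum, so that $\ell_{\mathcal R}=\sum_{v\in\mathcal R}\ell_v$. Put
$$\Delta(j)=\prod_{v\notin S_0}q_v^{\min(k_v,3)},\qquad\mu_0=\tfrac12\sum_{v\in\mathcal P}k_v\ell_v,\qquad\mu=\sum_{v\in\mathcal M}k_v\ell_v+\tfrac32\ell_{\mathcal R}+\mu_0.$$
Call $j$ *large* if $h(j)+\mu_0\ge2.1\mu$.

**Theorem 3.2.** *For some $\eta_0>0$, there are $O(X^{5/6-\eta_0})$ large $j\in F$ with $\Delta(j)\le X$.*

We assume this for the rest of the section. Let $W=\prod q_v^{e_v}$ be either $\Delta_r$ or $N$. When $W=N$ we count only curves with $R(E)\le X^\eta$.

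**Proposition 3.3.** *If $\eta$ is small enough, the number of curves with $W\le X$ and $\operatorname{ht}>TW$ is $O(X^{5/6}T^{-1/20}+X^{5/6-\eta})$.*

*Proof.* In both cases $\Delta_3\le X'=X^{1+2\eta}$. There are at most $X'^{1/2+o(1)}$ such curves with $j\in\{0,1728\}$. Any other $j$ has at most $X^{o(1)}(X'/\Delta(j))^{1/3}$ such twists. So Theorem 3.2 disposes of the curves with large $j$.

For the others, write $v(\mathfrak D)=g_v+n_v$ with $n_v=\max(0,-v(j))$. Then $g_v$ is bounded, and $g_v\le10$ outside $S_0$. Let $\Sigma$ consist of the finite places which lie in $S_0$, are additive, or have $e_v\ne v(\mathfrak D)$. The *shape* of $E$ consists of $\Sigma$, the triples $(g_v,n_v,e_v)$ for $v\in\Sigma$, and dyadic ranges for $W$ and for each $J_v=\max(1,|j|_v)$, $v\mid\infty$. Put $J=\prod J_v$.

For a given shape, $\operatorname{ht}\asymp Y=WT'$, where $T'=J\prod_\Sigma q_v^{g_v+n_v-e_v}\gg T$. After scaling by a unit, $c_4$ has $O(Y^{1/3}\prod_\Sigma q_v^{-g_v/3})$ values. Given $c_4$, the element $c_6$ lies in $O(1)$ products of discs of volume $O(Y^{1/2}/J)$. It also lies in $O(2^{|\Sigma|})$ classes modulo an ideal of norm $\gg\prod_\Sigma q_v^{g_v/2+n_v}$. Since $\operatorname{ht}=e^{h(j)}\prod q_v^{g_v}$, the number of curves of this shape is
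$$\ll W^{5/6}J^{-1/6}\prod_{v\in\Sigma}2q_v^{-n_v/6-5e_v/6}+2^{|\Sigma|}e^{h(j)/3}.$$

Multiply the first term by $(T'/T)^{1/20}\gg1$ and sum over all shapes. The resulting Euler product converges, its factors being $1+O(q_v^{-7/6+1/20})$. This gives $O(X^{5/6}T^{-1/20})$.

For the second term we use $h(j)<2.1\mu-\mu_0$. A prime contributes $0.7\ell_v$ to $\frac13(2.1\mu-\mu_0)$ for type $\mathrm I_1$, less than $0.4\ell_v$ for type II, and at most $1.4\ell_v$ always. Hence
$$\tfrac13h(j)+\ell_\Sigma\le0.8\log\Delta_3+\eta\log X+O(1),$$
where $\eta\log X$ allows for primes of type $\mathrm I_2$ in $\Sigma$. Each $\Sigma$ occurs in $X^{o(1)}$ shapes, so the second terms total at most $X^{0.8+3\eta+o(1)}$. ∎

### 3.3. Proofs of the theorems of the Introduction

Consider the curves with $|j|_v\le T$ for all $v\mid\infty$ and $q_v^{v(\mathfrak D)-e_v}\le T$ for all finite $v$. Only finitely many vectors $(v(\mathfrak D)-e_v)_v$ occur. Each defines a large family on which $\Delta_\infty/W$ is constant, so Proposition 3.1 applies to it. Summing gives the formulas of Theorems 1.1 and 1.3 with truncated integrals. Every other curve has $\operatorname{ht}>TW$. Both theorems now follow from Proposition 3.3 on letting $T\to\infty$.

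Proposition 3.3 also contains the first part of Theorem 1.2. For the second part, the 2-Selmer group has bounded average size in the ordering by height [Sh, BSW], so $\sum_{\operatorname{ht}\le Y}2^{\operatorname{rank}}\ll Y^{5/6}$. This handles $\operatorname{ht}\le X$. For $2^iX<\operatorname{ht}\le2^{i+1}X$ with $i\le\log X$, use $\operatorname{rank}\le i+2^{\operatorname{rank}-i}$. The sum of the ranks in this range is
$$\ll i\,(X^{5/6}2^{-i/20}+X^{5/6-\eta})+X^{5/6}2^{-i/6}.$$
The number of remaining curves has a power saving, and each has rank $O(\log X)$ by 2-descent. ∎

## 4. General results on determinants

### 4.1. Frames and patches

A *frame* on $\mathbb P^1_F$ is a choice of $\Gamma_v\in\mathrm{SL}_2(\bar F_v)$ for every $v$, integral for almost all $v$. We specify it by the corresponding coordinate at each place. The norm $\|\cdot\|_v$ of a vector, form or vector field is the largest absolute value of its coefficients in these coordinates. Its height is $h=\sum_v\log\|\cdot\|_v$.

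Replacing a coordinate $x$ by $(x-x_0)/\varpi$, where $|x_0|\le1$ and $|\varpi|=e^{-s}$, is called *zooming by $s$*. It lowers by $s/2$ the height of every point with $|x-x_0|\le e^{-s}$, up to $O_v(1)$.

In this section frames are *bounded*: $\sum_v\log\|\Gamma_v\|_v=O(\log X)$, and $\Gamma_v$ is integral at all but $O(\log X)$ places. Heights of objects of bounded degree then differ from the usual ones by $O(\log X)$.

**Lemma 4.1.** *Suppose that a set of rational points has height at most $H$ and lies in a disc of chordal radius $e^{-s_v}$ for each $v\in S$, where $|S|=O(\log X)$. Then it has at most $X^{o(1)}(1+e^{2H-s_S})$ elements.*

*Proof.* Take a prime $\mathfrak l\notin S$ at which the frame is integral. If two distinct points are congruent modulo $\mathfrak l$, the product formula for their determinant gives $s_S+\log \mathrm N\mathfrak l\le2H+O(1)$. Choose the least $\mathfrak l$ for which this fails. ∎

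Now frame both factors of $\mathbb P^1\times\mathbb P^1$, with coordinates $x,t$, and let $0<\theta\le z$. A set lies in a *$(\theta,z)$-patch* at $v$ if, perhaps after inverting or interchanging the coordinates, its points satisfy
$$|\xi|\le e^{-\theta},\quad|\zeta|\le e^{-z},\qquad\text{where }\xi=x-x_0,\quad\zeta=t-\alpha(\xi).$$
Here $|x_0|\ll_v1$, and $\alpha=\sum\alpha_i\xi^i$ with $\log|\alpha_i|\le(i+1)O_v(1)$. We ignore patches at $v\in S_0$ with $\theta$ bounded.

For a form $Q$, scaled to have $\|Q\|_v=1$ and expanded as $\sum Q_{ij}\xi^i\zeta^j$, put
$$w_v(Q)=\min_{i,j}\,(i\theta+jz-\log|Q_{ij}|).$$

### 4.2. Points on a curve

**Proposition 4.2.** *Let $Q$ be an absolutely irreducible form over $F$ of bounded bidegree $(A,B)$. Let $\mathcal C$ be a set of rational zeros of $Q$ with $h(x)\le a$ and $h(t)\le b$, lying in a $(\theta_v,z_v)$-patch for each $v\in S$. Suppose that $z_v/\theta_v$ is bounded, and that $a,b,z_S,|S|=O(\log X)$. Let $m,n\ge0$ be real, with $M=mB+nA\asymp m+n>0$. Then*
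$$\log\#\mathcal C\le\max\Bigl(0,\ \frac{2(ma+nb)}M-\frac{2mn\,h(Q)}{M^2}-G\Bigr)+o(\log X),\qquad G=\sum_{v\in S}\frac{\theta_vz_v}{w_v(Q)}.$$

*Proof.* We may assume that $\#\mathcal C>2AB$. Then $\mathcal C$ determines $Q$, and $h(Q)=O(\log X)$ by Cramer's rule. By homogeneity and continuity we may take $m\ge A$ and $n\ge B$ to be integers, with $m+n$ large but fixed.

The forms of bidegree $(m,n)$ modulo $Q$ make up a space of dimension $M_0=M+O(1)$. By Bézout's theorem, any $M+1$ points of $\mathcal C$ include $M_0$ whose evaluation functionals are independent. These span the annihilator of the multiples of $Q$. By duality and Gauss's lemma, the vector of maximal minors of their evaluation matrix has height
$$(m-A+1)(n-B+1)h(Q)+O(1).\tag{4.1}$$
We bound these minors at each place, with the points scaled to have norm $1$.

Fix $v\in S$ and omit subscripts, and also errors $O_v(1)$. Since $Q$ has a zero in the patch, $\theta\le w\ll\theta$. Replacing $\alpha$ by a Taylor polynomial of large bounded degree does not affect the patch or $w$, and makes our forms polynomials in $\xi,\zeta$.

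Let $\|\cdot\|_0$ be the Gauss norm on such polynomials, and $\|\cdot\|_1$ the Gauss norm giving $\xi^i\zeta^j$ the size $e^{-i\theta-jz}$. Put $\|\cdot\|_T=\max(\|\cdot\|_0,e^T\|\cdot\|_1)$. Let $V,V'$ be spaces of polynomials of large bounded degrees with $QV'\subset V$.

On $V$, the logarithm of the determinant of $\|\cdot\|_T$ relative to $\|\cdot\|_0$ is $\sum_{i,j}\max(0,T-i\theta-jz)$. Gauss norms are multiplicative, so on $QV'$ it is the same sum with $T-w$ in place of $T$. On $V/QV'$ it is the difference, which is at most
$$w\,\#\{(i,j):i\theta+jz<T\}\le\frac{w(T+\theta+z)^2}{2\theta z}.$$
Evaluation at a point of $\mathcal C$ factors through $V/QV'$ and has norm at most $e^{-T}$ for $\|\cdot\|_T$. Diagonalise the two quotient norms simultaneously. Since $\|\cdot\|_T\ge\|\cdot\|_0$, each minor has logarithm at most $-M_0T+w(T+\theta+z)^2/(2\theta z)$. With $T=M_0\theta z/w-\theta-z$ this equals
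$$-\tfrac12M_0^2\,\theta z/w+M_0(\theta+z).$$

Next let $\mathfrak l\notin S$ be a prime of norm $X^{O(1)}$ at which the frames are integral. Suppose that the points reduce to one smooth point modulo $\mathfrak l$. Expansion in a local parameter shows that the minors are divisible by $\mathfrak l^{M_0(M_0-1)/2}$. Using the trivial bound at the other places and comparing with (4.1), we obtain
$$mn\,h(Q)\le M(ma+nb)-\tfrac12M^2(G+\log\mathrm N\mathfrak l)+O(M\log X).$$
Let $\log\mathrm N\mathfrak l$ exceed the maximum in the statement by $\delta\log X$. For $m+n$ large in terms of $\delta$ the inequality fails, so each of the $O(\mathrm N\mathfrak l)$ smooth residue classes contains at most $M$ points.

Finally, there are $O(1)$ singular points. At a smooth point the gradient of $Q$ has affine height $O(\log X)$, so the point is singular modulo only $O_\delta(1)$ primes of this size. Hence boundedly many primes $\mathfrak l$ suffice. ∎

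## 5. Large $j$-invariants I: pencils of quartics

### 5.1. A pencil and its differential equation

For a binary quartic $f(t,s)$, written with binomial coefficients, let $I$ and $J$ be the usual invariants of degrees $2$ and $3$. We consider forms with $I=0$ and $J\neq0$, and put
$$H=(f_{ts}^2-f_{tt}f_{ss})/144,\qquad\phi=4H^3/(Jf^3).$$
Over an algebraic closure there are twelve *tetrahedral coordinates* $t$, in which $f$ is a multiple of $t^3-1$, with one root at $\infty$. In such a coordinate
$$H\propto t(t^3+8),\qquad\phi=\frac{\psi(\psi+8)^3}{64(\psi-1)^3},\qquad\psi=t^3.\tag{5.1}$$
The root $\infty$ of $f$ is rational if and only if the root $0$ of $H$ is. In that case $\psi$ is defined over the base field, and $t$ is a constant times a rational coordinate.

The polar $g=u_1H_t+u_2H_s$ of $H$ at a point $\mathbf u$ with coordinate $u$ is proportional to
$$ut^3+6t+2u,\qquad\text{of discriminant }-108u(u^3+8).\tag{5.2}$$
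It satisfies $f_{tt}g_{ss}-2f_{ts}g_{ts}+f_{ss}g_{tt}=0$.

Conversely, for a separable cubic $g$, this linear equation defines a pencil of quartics. In any of the six coordinates $t$ which put the roots of $g$ at $\infty,\pm1$, the pencil is
$$f_x=x(t^4-6t^2-3)-8t,\qquad J=4x(x^2-1),\qquad H=x^2(t^4+6t^2-3)+4x(t^3+t)+4.$$
We call $(x,t)$ *standard coordinates*. The six choices permute $x=0,\pm1$ in all possible ways. The cubic $g$ is the polar of $H$ at $t=-1/x$, and substitution gives
$$\phi(\mathbf u)=\frac{27x^2(1-x^2)^2}{(1+3x^2)^3}.\tag{5.3}$$

Let $D$ be the curve $f_x(t)=0$, which is the graph $x=8t/(t^4-6t^2-3)$. Over the $x$-line it is ramified only at the three triple roots $(0,\infty)$ and $(\pm1,\mp1)$. The vector field
$$\partial=6x(1-x^2)\,\partial_x+(xt^2-2t-3x)\,\partial_t$$
satisfies
$$\partial f_x=(4xt-2-6x^2)f_x,\qquad\partial H=(4xt-12x^2)H,\qquad\partial\phi=0.$$
It is a section of the tangent bundle twisted by $\mathcal O(1,0)$, with isolated zeros. So it is determined by $\phi$ up to a scalar, and is the same up to a scalar in all standard coordinates. We lift it to the divergence-free derivation on bihomogeneous forms. This raises the degree in $x$ by one and preserves the degree in $t$.

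**Lemma 5.1.** *Let $Q\neq0$ have bidegree $(A,B)$, with $A\le20$ and $B\le3$. If $S_0$ is large enough, the following hold in standard coordinates.*

1. *For a patch along $D$, written as a graph over the $t$-line, $w_v(Q)\le(4A+B)\theta+O_v(1)$.*
2. *If $B=2$, then for a patch along the branch $t=\alpha(x)$ of $D$ through $(0,0)$, with small centre, $2w_v(Q)\le(3A+3)\theta+z+O_v(1)$.*

*Proof.* (1) Restriction to $D$ is an injective linear map, defined over $\mathbb Q$, to forms of degree $4A+B$ in $t$. It therefore preserves norms at almost all places, and does so up to constants at the others. So $1\ll_v|Q_{i0}|$ for some $i\le4A+B$.

(2) Work first over $\mathbb C$. The monodromy of $\partial$ acts on the four roots of $f_x$ transitively and is generated by 3-cycles. It is therefore the tetrahedral group, which acts irreducibly on binary quadratics. Hence $Q,\partial Q,\partial^2Q$ are independent over $\mathbb C(x)$, and their determinant is a nonzero form of degree $3A+3$.

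For $i_0\ge i_1$, the ideal $(x^{i_0},x^{i_1}\zeta,\zeta^2)$ is stable under $\partial$, because $x\mid\partial x$ and $\zeta\mid\partial\zeta$. If it contains $Q$, the determinant is divisible by $x^{i_0+i_1}$. Thus when $i_0+i_1=3A+4$, the rational linear forms $Q_{i0}$ $(i<i_0)$ and $Q_{i1}$ $(i<i_1)$ have no common nontrivial zero. After enlarging $S_0$, they cannot all be small when $\|Q\|_v=1$. By continuity the same holds for a small centre.

But $Q_{i0}$ is small for $i\theta<w_v-O_v(1)$, and $Q_{i1}$ is small for $i\theta<w_v-z-O_v(1)$. The bound follows. ∎

**Lemma 5.2.** *Let $Q\ne0$ have bidegree $(m,n)$, and let $k>n$. Suppose that $Q,\partial Q,\dots,\partial^kQ$ vanish on a set of points with distinct values of $x\ne0,\pm1$ and distinct values of $\phi$. Then the set has at most $n+(n+1)(m+n)/(k-n)$ elements.*

*Proof.* The form $Q$ vanishes identically on the integral curves of $\partial$ through at most $n$ of the points, since $\phi$ is constant on each. Consider any other point.

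Near it, the flow of $\partial$ acts linearly on the homogeneous $t$-coordinates. Along the flow, $Q$ is therefore a form of degree $n$ in their initial values, whose coefficients are functions of time. Let these functions span a space of dimension $s\le n+1$ over $\mathbb C$. By the Wronskian criterion, $s$ is the rank of $Q,\partial Q,\dots$ over $\mathbb C(x)$, and the first $s$ of these forms are independent.

The space contains a nonzero function vanishing to order greater than $k$. So the Wronskian of any $s$ of its elements vanishes to order at least $k-n$. As the flow is invertible, so does every maximal minor of the coefficient matrix of $Q,\dots,\partial^{s-1}Q$. One such minor is a nonzero form in $x$ of degree at most $(n+1)(m+n)$. ∎

**Lemma 5.3.** *On an irreducible curve $Y:Q=0$ of bidegree $(A,1)$, with $A\ge1$ and $\phi|_Y$ nonconstant, $\phi$ has at least two poles of order at least $3$.*

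*Proof.* Every point of $Y\cap D$ other than a triple root is such a pole. Suppose that there is at most one, and that $Y$ passes through $i$ triple roots. At these $D$ is tangent to the fibre, so $Y$ meets it transversally. The remaining intersection therefore has multiplicity $4A+1-i$.

Since $\partial$ is tangent to $D$, the section $\partial Q|_Y$ vanishes there to order at least $4A-i$. It also vanishes at the triple roots, which are zeros of $\partial$. But it is nonzero of degree $2A+1<4A$. ∎

### 5.2. The quartic attached to $j$

We begin the proof of Theorem 3.2. We may assume that $X/2<\Delta(j)\le X$, so that $\mu\asymp\log X$. Put $S=S_0\cup\mathcal R$ and $\lambda_v=\log^+|j|_v$. Note that $|S|\ll\log X/\log\log X$.

Choose $S_0$-integers $c_4,c_6$ with invariant $j$ and with $v(c_4^3-c_6^2)=k_v$ outside $S_0$. Mordell's quartic
$$f=t^4-6c_4t^2-8c_6t-3c_4^2$$
has $I=0$ and $J=4(c_4^3-c_6^2)$. The rational point $t_j=\infty$ has $\phi(t_j)=j/1728$.

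By von Känel [vK, Theorem (i)], a curve with $s$ bad primes, whose norms have product $M$, has a model of logarithmic height at most $(s+2)^{O(s+1)}M^{O(1)}$. Hence
$$h(j)\le X^{O(1)}.\tag{5.4}$$

We shall twice use the following rounding, with $\omega=(\log\log X)^{-1/3}$. A number in $[1,X^{O(1)}]$ is fixed to within a factor $1+\omega$ by $X^{o(1)}$ choices. Nonnegative numbers $(\pi_v)_{v\in S}$ of bounded sum may be rounded down to multiples of $\omega/|S|$ in $2^{O(|S|/\omega)}=X^{o(1)}$ ways.

**Lemma 5.4.** *The form $f$ has a root in $F$ for at most $X^{2/3+o(1)}$ values of $j$.*

*Proof.* Fix $\mathcal R$ and $\mathcal P$. Then $\psi=\psi(t_j)$ lies in $F$, and we put $\chi=\psi/(\psi-1)$. By (5.1), $3\mid v(\chi)$ outside $S\cup\mathcal P$. So $\chi=cs^3$ with $s\in F$, for one of $X^{o(1)}$ elements $c$ of height $O(\log X)$.

Frame the $s$-line by $c^{1/3}s$, so that $s$ has height $H=h(\chi)/3$. Outside $S$, the zeros of $\chi-1=1/(\psi-1)$ have total logarithmic size at most $\lambda_{\mathcal M}$. So at the places of $S$, the coordinate $c^{1/3}s$ is within $e^{-s_v}$ of cube roots of unity, where $s_S\ge3H-\lambda_{\mathcal M}-O(1)$.

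Fix these roots of unity, and round $H$ and the $s_v/H$. Apply Lemma 4.1, with and without the discs. Each of the resulting sets has logarithmic size at most
$$\max\bigl(0,\min(2H,\lambda_{\mathcal M}-H)+o(H)\bigr)+o(\log X)\le\tfrac23\lambda_{\mathcal M}+o(\log X).$$
Since $\lambda_{\mathcal M}\le\log X-2\ell_{\mathcal R\cup\mathcal P}$, we can sum over $\mathcal R$ and $\mathcal P$. ∎

From now on $f$, and hence $H$, has no root in $F$. Fix a small $\epsilon>0$ and define positive numbers $a,b,\theta,z$ by
$$6a=\mu+\theta,\qquad12(a+b)=h(j)+\mu_0,\qquad z=4b+2a,\qquad\theta z=\tfrac92(1+\epsilon)^2ab.\tag{5.5}$$
As $b/a$ increases from $0$ to $\infty$, the ratio $12(a+b)/(6a-\theta)$ increases from $2$ to $\infty$. Since $j$ is large, there is a unique solution, and it has $b\gg a\asymp\theta\asymp\log X$.

These equations give $3z+\theta=\lambda_S-\frac32\ell_{\mathcal R}$. So for $v\in S$ we can write $(\theta_v,z_v)=\pi_v(\theta,z)$, with $\pi_v\ge0$ and $\pi_S=1$, in such a way that
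$$3z_v+\theta_v=\lambda_v-\tfrac32\ell_v\quad(v\in\mathcal R),\qquad3z_v+\theta_v=\lambda_v\quad(v\in S_0).$$

### 5.3. Choosing the pencil

Until the end of §5.4, relations at $v\in S_0$ between logarithmic quantities are understood up to $O(1)$. A letter without a subscript denotes the sum over all places.

Define a target $\tau_v$ as follows.

| $v$ | $\tau_v$ |
|---|---|
| in $\mathcal M$ | $\lambda_v$ |
| in $\mathcal R$ | the least element of $\lambda_v+\frac32\ell_v\mathbb Z$ exceeding $\theta_v$ |
| in $S_0$ | $\theta_v$ |
| in $\mathcal P$ | $\frac12k_v\ell_v$ |
| otherwise | $0$ |

Put $p_v=\theta_v+\frac32\ell_v-\tau_v\ge0$ for $v\in\mathcal R$, and $p_v=0$ otherwise. Then $\tau=6a-p$, and $\lambda_v-\tau_v\ge3z_v$ on $S$.

We now choose a box $\mathcal B_v\subset F_v^2$ at each place.

* Let $v\in\mathcal M\cup\mathcal R$, or let $v\in S_0$ with $\lambda_v$ large. Then $t_j$ is close to exactly one root of $f$, which is therefore $F_v$-rational. Put this root at $\infty$ in a tetrahedral coordinate. Let $\mathcal B_v$ be given in that coordinate by $|u_1|\le C_ve^{-\tau_v/3}$ and $|u_2|\le C_ve^{\tau_v/3}$, with both bounds attained. This is possible because $2\tau_v/\ell_v\equiv v(j)=v(\psi(t_j))\pmod3$ outside $S_0$.
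* At other $v\in S_0$, take a box on which the tetrahedral norm is $O(\operatorname{vol}(\mathcal B_v)^{1/2})$. This is possible because, up to scalars, there are finitely many classes of forms $f$ over $F_v$.
* At all remaining places take $\mathcal O_v^2$, in Mordell's coordinates.

Scale one archimedean box so that the product of the volumes is a suitable constant. Minkowski's theorem gives a nonzero $\mathbf u\in F^2$ lying in every box. Let $g$ be the polar of $H$ at $\mathbf u$. It is separable by (5.2), and defines a cubic étale algebra $K$.

Let $\nu_v=\log\|\mathbf u\|_v-\frac12\log\operatorname{vol}\mathcal B_v$, using tetrahedral norms. For the first kind of box put $\beta_v=\min(\tau_v,\frac32\log^+|1/u|_v)$, and otherwise put $\beta_v=0$. Define
$$\vartheta_v=\tfrac12\log^+|1/\phi(\mathbf u)|_v,\qquad d_v=\tfrac23(\vartheta_v-\beta_v)\ge0,\qquad y_v=\tfrac16(\tau_v+\beta_v)-\nu_v.$$
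Let $\sigma_v=\tau_v-\beta_v$ outside $\mathcal P$, and $\sigma_v=0$ on $\mathcal P$. Thus $\sigma_v$ measures how far $\mathbf u$ falls short of the target. At $v\in S_0$ we round $\beta_v$ and $d_v$ to integers, and replace $\beta_v$ by $0$ if it is below a large constant.

**Lemma 5.5.**

1. *We have $2y_v\ge\sigma_v\ge0$ for all $v$.*
2. *If $v\in\mathcal P$ and $k_v\in\{2,4\}$, then $d_v+2y_v\ge k_v\ell_v/6$.*
3. *Let $v\notin S\cup\mathcal P$. Then $d_v\in\ell_v\mathbb Z$, and either $\sigma_v=0$ or $\sigma_v\ge\ell_v$. If $d_v=\sigma_v=0$, then $K$ is unramified at $v$.*
4. *We have $d=4a-\frac23p-4y$ and $\beta=6a-p-\sigma-\mu_0$.*

*Proof.* For the first kind of box, $\nu_v\le\tau_v/3$ and $\nu_v\le\log^+|1/u|-\tau_v/3$. So $\nu_v\le\frac23\beta_v-\frac13\tau_v$, which is (1).

For the third kind, dividing $t$ by $\Delta^{1/6}$ gives $f$ good reduction. Hence $\|\mathbf u\|_v=\max(|u_1|q_v^{k_v/12},|u_2|q_v^{-k_v/12})$, and (1) follows again.

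Let $k_v=2$ or $4$. If $u_1$ is not a unit, then $y_v\ge k_v\ell_v/6$. If it is a unit, then so is $f(\mathbf u)$, while every coefficient of $H$ has valuation at least $k_v/2$. So $v(\phi(\mathbf u))\ge k_v/2$, giving $d_v\ge k_v\ell_v/6$. This proves (2).

If $k_v=0$, scale $\mathbf u$ to be primitive at $v$. Then $d_v=v(H(\mathbf u))\ell_v$, and (3) follows from (5.2). If $v\in\mathcal M$, then $\frac32\log|1/u|$ lies in $\tau_v+\frac32\ell_v\mathbb Z$ and is nonzero. This gives the first two assertions of (3). Moreover $K\otimes F_v$ is defined by $u^3t^3+6t+2$. When $d_v=\sigma_v=0$, the valuation $v(u^3)=2k_v$ is positive and even, so this algebra is unramified.

Tetrahedral coordinates are permuted by Galois and give the same norms outside $S_0$. So heights in a tetrahedral frame are Weil heights, and $h(\phi(\mathbf u))=12\nu$. Thus $\vartheta=6\nu$ and $d=4\nu-\frac23\beta$. Part (4) follows from the definitions. ∎

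### 5.4. Classes and clusters

For each algebra $K$ which occurs, fix a cubic $g_K$ defining it and a basis of its pencil, both of height $O(\log X)$. This is possible because $K$ has discriminant $X^{O(1)}$. A rational change of variable takes $g$ to a multiple of $g_K$. The pair $(f,t_j)$ then becomes a rational point $P_j=(x,t)$ of $\mathbb P^1\times\mathbb P^1$, with $\phi(P_j)=j/1728$. We scale $\partial$ to be defined over $F$.

At each place choose standard coordinates with $|x|\ll_v1$ and $1\ll_v|1-x^2|$. By (5.3), $|x|=e^{-\vartheta_v}$. Define *zoomed coordinates* by
$$x=\varpi^3x',\qquad t=t'/\varpi,\qquad|\varpi|=e^{-d_v/2}.$$
Then $|x'|=e^{-\beta_v}$, and $\varpi f_x=x'(t'^4-6\varpi^2t'^2-3\varpi^4)-8t'$.

**Lemma 5.6.** *In the zoomed frames,*
$$h(x)=\tfrac13\beta-\tfrac14d,\qquad h(t)=\tfrac1{12}h(j)-\tfrac16\beta,\qquad h(\partial)=\tfrac34d.$$
*For $v\in S$ with $z_v>0$, the point $t'$ is within $e^{-z_v}$ of a root of $f_x$ which is separated from the other roots. If $\beta_v>0$, this root lies on the branch through the origin.*

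Here "separated" means simple in the reduction, or at distance $\gg1$ from the other roots when $v\in S_0$.

*Proof.* In the standard frames heights are again Weil heights. So $h(\partial)=0$, and $h(x)=2\nu=\frac12d+\frac13\beta$ by (5.3). Zooming lowers $h(x)$ by $\frac34d$. In affine zoomed coordinates
$$\partial=6x'(1-\varpi^6x'^2)\,\partial_{x'}+(\varpi^2x't'^2-2t'-3\varpi^4x')\,\partial_{t'},\tag{5.6}$$
and the twist by $\mathcal O(1,0)$ contributes a factor $|\varpi|^{-3/2}$ to its norm. This gives $h(\partial)$.

In the coordinate $t''=x^{1/3}t=x'^{1/3}t'$, the quartic is proportional to $t''^4-6x^{2/3}t''^2-8t''-3x^{4/3}$. This has good reduction, so $t''$ defines the tetrahedral norm. In tetrahedral frames $t_j$ has height $h(j)/12$, and is at distance $e^{-\lambda_v/3}$ from a root. If $\beta_v=0$, then $t'$ defines the same norm as $t''$.

If $\beta_v>0$, then $x$ is small, and $\mathbf u$ has $t''=-x^{-2/3}$. So the tetrahedral coordinate in which $u$ is small is approximately a multiple of $1/t''$. The root near $t_j$ is therefore the one near $t''=0$. Passing to $t'$ multiplies distances by $e^{\beta_v/3}$, and $\beta_v\le\tau_v\le\lambda_v$. Hence $|t'|\ll_v1$, the logarithmic norm of $t_j$ drops by $\beta_v/6$, and the distance to the root is $e^{-(\lambda_v-\beta_v)/3}$. ∎

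Let $\mathcal M'$ be the set of $v\in\mathcal M$ with $\sigma_v>0$. Two values of $j$ belong to the same *class* if the following data agree:

* the algebra $K$, the sets $\mathcal R,\mathcal P,\mathcal M'$, and the $k_v$ on $\mathcal P$;
* all the $d_v$, and the $\beta_v$ on $S$;
* the choice of standard coordinates at each $v$ with $v\in S$ or $d_v>0$;
* the integer parts of $a$ and $\beta$, and the rounded values of $b$ and the $\pi_v$.

The members of a class share the same bounded zoomed frames. Attach to a class the ideal $\mathfrak n$ with local contributions given by
$$\log\mathrm N\mathfrak n=\ell_{\mathcal R\cup\mathcal P\cup\mathcal M'}+d-d_{S\cup\mathcal P}.$$

**Lemma 5.7.** *The sum of $1/\mathrm N\mathfrak n$ over all classes is at most $X^{o(1)}$.*

*Proof.* We have $\mathrm N\mathfrak n\le X^{O(1)}$. Outside $S_0$, the $d_v$ and $\beta_v$ are nonnegative multiples of $\ell_v/6$ with sum $O(\log X)$. So the divisor bound shows that $\mathfrak n$ and $K$ leave $X^{o(1)}$ choices for the other data.

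By Lemma 5.5(3), $K$ is unramified outside $S_0$ and $\mathfrak n$. By class field theory, the number of such $K$ with a given quadratic resolvent algebra $F'$ is at most $X^{o(1)}\#\mathrm{Cl}(F')[3]$. By Datskovsky and Wright [DW], the sum of $\#\mathrm{Cl}(F')[3]$ over quadratic extensions with relative discriminant of norm at most $Y$ is $O(Y)$. Partial summation finishes the proof. ∎

Fix a class, and from now on use the parameters of one of its members. We divide the class into *clusters* in two steps.

First, at each $v\in S$ we fix a disc of radius $e^{-\theta_v}$ containing $x'$, and the root in Lemma 5.6. We already have $|x'|\le e^{-\beta_v}$, and $\theta_v-\beta_v\le\sigma_v$. So at $v\in S_0$ there are $O(e^{\sigma_v})$ choices.

For $v\in\mathcal R$, the set $\mathbb P^1(F_v)$ is the boundary of a $(q_v+1)$-regular tree with edges of length $\ell_v$. So there are $O(q_v^i)$ choices, where $i=\max(0,\lceil(\theta_v-\beta_v)/\ell_v\rceil)$. Here $\theta_v-\beta_v=\sigma_v+p_v-\frac32\ell_v$ and $\sigma_v\in\frac12\ell_v\mathbb Z$. If $i>0$, it follows that
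$$i\ell_v\le\sigma_v+\min(\tfrac12\ell_v,\ p_v-\tfrac12\ell_v)\le\sigma_v+\tfrac13p_v+\tfrac16\ell_v.$$

Second, choose a prime outside $S$, of norm $X^{o(1)}$, at which the frames are integral. At this prime fix discs of radii $e^{-s_1}$ and $e^{-s_2}$ containing $x$ and $t$, and zoom into them. Here, up to $o(a)$,
$$s_1=2y-\tfrac23\sigma\ge\tfrac13\sigma,\qquad s_2=\tfrac13(\sigma+p)+\tfrac16\mu_0.$$
The logarithm of the number of clusters is at most
$$s_1+s_2+\sigma_S+\tfrac13p+\tfrac16\ell_{\mathcal R}+o(a).\tag{5.7}$$

The last zoom raises $h(\partial)$ by at most $\frac12s_1+\max(s_1,s_2)\le\frac32s_1+\frac13p+\frac16\mu_0$. By Lemmas 5.5(4) and 5.6, it leaves $h(x)=a-\frac16p-\frac13\mu_0+o(a)$. The same lemmas show that every point of a cluster satisfies
$$h(x)\le a+o(a),\qquad h(t)\le b+o(b),\qquad h(x)+h(\partial)+\sigma\le4a+o(a).\tag{5.8}$$

Finally, replace each $\pi_v$ by its rounded value times $1-C\omega$, for a large constant $C$. By Lemma 5.6 and the implicit function theorem, each cluster lies in a $(\theta_v,z_v)$-patch along $D$, with $\xi=x'-x'_0$, at each $v\in S$ with $\pi_v\ne0$. Now $\pi_S=1-o(1)$, and every nonzero $\theta_v$ tends to infinity with $X$.

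## 6. Large $j$-invariants II: counting in a cluster

**Proposition 6.1.** *If $\epsilon$ is small enough, there is $\eta_1>0$ such that every cluster $\mathcal C$ satisfies*
$$\log\#\mathcal C\le(1-\eta_1)a-\tfrac56\theta+d_S+\tfrac13\sigma+o(a).$$

### 6.1. Deduction of Theorem 3.2

Add $\log\mathrm N\mathfrak n$, the bound (5.7) and the bound of Proposition 6.1. Lemma 5.5 gives $\ell_{\mathcal M'}\le\sigma_{\mathcal M}$ and $2y-\sigma\ge2y_{\mathcal P}$, and also
$$d+s_1+s_2+\tfrac13\sigma=4a-2y-\tfrac13p+\tfrac16\mu_0.$$
Since $5a-\frac56\theta=\frac56\mu$, we obtain
$$\log(\mathrm N\mathfrak n\cdot\#\text{class})\le\tfrac56\mu+\tfrac76\ell_{\mathcal R}+\ell_{\mathcal P}+\tfrac16\mu_0-d_{\mathcal P}-2y_{\mathcal P}-\eta_1a+o(a).$$
By Lemma 5.5(2), the coefficient of $\ell_v$ on the right is at most the following.

| $\mathcal M$ | $\mathcal R$ | $\mathcal P$, $k_v=2$ | $\mathcal P$, $k_v=3$ | $\mathcal P$, $k_v=4$ |
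|---|---|---|---|---|
| $5k_v/6$ | $29/12$ | $5/3$ | $5/2$ | $7/3$ |

Each entry is at most $\frac56\min(k_v,3)$. So a class has at most $X^{5/6+o(1)}e^{-\eta_1a}/\mathrm N\mathfrak n$ members. Since $a\gg\log X$, Lemmas 5.7 and 5.4 give Theorem 3.2. ∎

### 6.2. Proof of Proposition 6.1

The points of $\mathcal C$ have distinct values of $\phi$. They also have distinct values of $x$. Otherwise two different values of $t$ would be within $e^{-z_v}$ of each other for all $v\in S$, and the product formula would give $z\le(2+o(1))b$.

#### The auxiliary form

Let $n$ be large in terms of $\epsilon$, and put
$$m=\lfloor nb/a\rfloor,\qquad M=(m+1)(n+1),\qquad k=\lfloor c\epsilon m\rfloor,$$
where $c>0$ is a small constant. By (5.4), $\log(m+n)=O(a)$. We claim that some nonzero form $Q$ of bidegree $(m,n)$ has $\partial^iQ=0$ on $\mathcal C$ for all $i\le k$.

Suppose not. Then $M$ of the functionals $Q\mapsto\partial^iQ(P)$ have a nonzero determinant in $F$. It may be computed in any frame, since frames have determinant one. At each place, divide each row by $\|x\|_v^{m+i}\|t\|_v^n\|\partial\|_v^i$. Outside $S_0$ the entries become integral.

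In a patch, $\partial$ acts on dehomogenised forms as $c_1\partial_\xi+c_2\zeta\partial_\zeta+c_3$ with integral coefficients, because it is tangent to $D$. So each functional takes $\xi^{i'}\zeta^{j'}$ to a number of size at most $e^{k\theta_v-i'\theta_v-j'z_v}$.

Expand the determinant by the Cauchy–Binet formula. Each term involves $M$ distinct monomials. Comparing the corresponding unit squares with a triangle of area $M$ shows that their weights $i'\theta_v+j'z_v$ have sum at least
$$\tfrac23M\sqrt{2M\theta_vz_v}-Mz_v.$$

At $v\in S_0$, Cauchy's estimates introduce a factor $\exp O(m+n+k\log(m+n))$ in each row. They also introduce factors $e^{O(i'+j')}$. These, and the summation over the terms, are absorbed by lowering $\theta_v$ and $z_v$ by a constant.

The product formula and (5.8) now give
$$0\le ma+nb-\tfrac23\sqrt{2M\theta z}+O(b+ka)+o(nb).$$
By (5.5), the first three terms total at most $-2\epsilon nb$. This is a contradiction for large $n$ and small $c$, which proves the claim.

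If $k\ge2n$, Lemma 5.2 gives $\#\mathcal C=O_\epsilon(1)$. This suffices, because $a-\frac56\theta\ge(\frac1{16}-O(\epsilon))a$.

Otherwise $b=O_\epsilon(a)$, and $\mathcal C$ lies on a curve of bounded bidegree. It is enough to count the points on one component $Y$. Components not defined over $F$ have $O(1)$ rational points, and a component on which $x$ or $\phi$ is constant contains at most one point of $\mathcal C$. So let $Y:Q=0$ now be absolutely irreducible over $F$, of bidegree $(A,B)$ with $B\ge1$, and with $\phi|_Y$ nonconstant.

Put
$$L=b/a,\qquad Z=z/a=4L+2,\qquad\Theta=\theta/a,\qquad\rho=\theta/z\le\tfrac17,\qquad\kappa_0=1-\tfrac56\Theta.$$
Say that $Y$ has *exponent* $\kappa$ if
$$\log\#(\mathcal C\cap Y)\le\max(\kappa,0)\,a+d_S+\tfrac13\sigma+o(a).$$
We must find an exponent which is less than $\kappa_0$ by a fixed amount.

#### A bound for every component

The form $\partial Q$ does not vanish on $Y$. So either $\mathcal C\cap Y$ is bounded or it contains a point $P$ with $\partial Q(P)\neq0$.

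In a patch, (5.6) gives $|\partial\xi|\ll_ve^{-\beta_v}$ and $|\partial\zeta|\ll_ve^{-z_v}$ at $P$. As $\theta_v-\beta_v\le\sigma_v+O_v(1)$, the normalised value of $\partial Q(P)$ is $\ll_ve^{\sigma_v-w_v(Q)}$. Put $w=\sum_vw_v(Q)$ and $M=Aa+Bb$. The product formula and (5.8) give
$$w\le h(Q)+M+4a+o(a).$$
By Cauchy–Schwarz, $G\ge(1-o(1))\theta z/w$, which is at least $9ab/(2w)$. Apply Proposition 4.2 with $(m,n)=(b,a)$. Up to $o(a)$, the expression there is at most
$$\frac{2ab}{M^2}\Bigl(4a+3M-w-\frac{9M^2}{4w}\Bigr)\le\frac{8a^2b}{M^2}.$$
So $Y$ has exponent
$$\kappa_1=\frac{8L}{(A+BL)^2}.$$
In particular $\kappa_1\le8/L$, and $\kappa_1\le2/(AB)$ if $A\ge1$.

#### Components with $B=1$ and $A\ge1$

These have exponent $0$. To see this, regard $\phi|_Y$ as a rational function of bounded degree in a rational coordinate $x$. At our points both $x$ and $\phi$ have height $O(\log X)$. By interpolation, we may assume that the function itself has height $O(\log X)$.

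By Lemma 5.3 it has two poles of order at least $3$. They are the zeros of integral linear forms $l_1,l_2$ of size $X^{O(1)}$, over an extension of bounded degree. Exclude the primes above $S$, the ramified primes, and the primes dividing the relevant resultants and contents. Their norms have product $X^{O(1)}$.

At any other prime, a point congruent to one of these poles would have $v(j)\le-3$, which is impossible outside $S$. So $l_1(x)/l_2(x)$ is a unit away from the excluded primes, and has height $O(\log X)$. By the divisor bound and the count of units of bounded height, it takes $X^{o(1)}$ values. It determines $x$.

#### Components with $B=2$ or $3$, and $A\le20$

Return to standard coordinates at the places of $S$. This raises $h(x)$ by $\frac34d_S$. Put $z_v^*=z_v-\frac12d_v$, and ignore places where this is not positive.

The map $t=t'/\varpi$ expands chordal distances by at most $e^{d_v/2}$. So $t$ is within $e^{-z_v^*}$ of the chosen root. That root still varies by $\ll_ve^{-\theta_v}$ over the cluster. Indeed, if $\varpi$ is small, then either the root lies on the branch through the origin, or it has $1\ll_v|t'|$ and we use the coordinate $1/t=\varpi/t'$.

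Thus, up to $O_v(1)$, the cluster lies in a $(\rho z_v^*,z_v^*)$-patch as in Lemma 5.1(1). When $\beta_v>0$, it also lies in one as in Lemma 5.1(2). Put
$$\gamma=\frac1{(4A+B)\rho},\qquad\gamma'=\frac2{1+(3A+3)\rho}.$$
By that lemma, the place $v$ contributes at least $\gamma\theta_v-\frac17d_v-O_v(1)$ to $G$. If $B=2$ and $\beta_v>0$, we may replace $\gamma$ by $\gamma'$. The sum of the $\theta_v$ with $\beta_v=0$ is at most $\sigma+O(1)$.

Apply Proposition 4.2 with $(m,n)=(1,0)$. Since $\frac34+\frac17<1$, we obtain the exponents
$$\kappa_2=1-\min(\gamma',\gamma+\tfrac13)\,\Theta\quad(B=2),\qquad\kappa_3=\tfrac23-\frac Z{4A+3}\quad(B=3).$$

#### Components with $A=0$

Here $B=1$ and $t$ is constant. The patch just described confines $x$ to a disc of radius $e^{-z_v^*}$. So $x'$ lies in a disc of radius $e^{2d_v-z_v}$, and also in one of radius $e^{-\theta_v}$. Apply Lemma 4.1 in the zoomed frames, with the geometric mean of these radii. This gives the exponent
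$$\kappa_4=2-\tfrac12(Z+\Theta).$$

#### Comparison of the exponents

First take $\epsilon=0$, so that
$$\Theta=\frac{9L}{2Z},\qquad\rho=\frac{9(Z-2)}{8Z^2},\qquad\kappa_0=\frac{L+8}{16L+8}=\frac1{16}+\frac{15}{8Z}.$$
The inequality $\kappa_1<\kappa_0$ is equivalent to the positivity of
$$\Phi=(L+8)(A+BL)^2-64L(2L+1).$$
For every $L>0$, each component has an exponent less than $\kappa_0$:

* If $A=0$, then $\kappa_0-\kappa_4=2L-\Theta/3>0$.
* If $B=1$ and $A\ge1$, the exponent is $0$.
* If $B\ge4$, then $\Phi\ge16L^3+8L^2+L+8>0$.
* If $B=3$ and $A\ge3$, then $\Phi\ge L(9L^2-38L+89)+72>0$.
* If $B=3$ and $A\le2$, then $\kappa_0-\kappa_3>\frac{15}{8Z}+\frac Z{11}-\frac23\ge2\sqrt{15/88}-\frac23>0$.
* If $B=2$ and $A>1/\kappa_0$, then $\kappa_1\le1/A<\kappa_0$.

In the remaining case $B=2$ and $A\le1/\kappa_0<16$. Then
$$(3A+3)\rho\le\frac{27(17Z+30)(Z-2)}{8Z^2(Z+30)}<\frac75,$$
where the last inequality follows from
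$$56Z^3-615Z^2+540Z+8100=(Z-7)^2(56Z+169)+162Z-181>0\qquad(Z>2).$$
Hence $\gamma'>5/6$ and $\gamma>15/28>1/2$, so that $\kappa_2<\kappa_0$.

It remains to make the margin uniform. If $L\ge200$ or $AB>40$, then $\kappa_1\le1/20$, whereas $\kappa_0\ge1/16-O(\epsilon)$. Otherwise $L$ lies in a fixed compact subset of $(0,\infty)$, and $(A,B)$ lies in a fixed finite set. All the exponents are continuous in $(L,\epsilon)$. So the strict inequalities above persist, with a fixed margin $\eta_1>0$, for all small $\epsilon$.

This completes the proof of Proposition 6.1, and hence of Theorems 3.2 and 1.1–1.3. ∎
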